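\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\Om{\Omega}
\newcommand\Lam{\Lambda}
\newcommand\lam{\lambda}
\newcommand\eps{\varepsilon}
\newcommand\one{\mathbf{1}}
\newcommand\HS{\mathrm{HS}}
\newcommand{\dotprod}[2]{\langle #1 , #2 \rangle}
\DeclareMathOperator{\conv}{conv}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\begin{document}

\title[Condition numbers of exponential Riesz bases]
{Condition numbers of exponential Riesz bases on convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a convex body in $\R^d$ tiles the space by translations if it has a Riesz basis of exponentials with condition number less than $16/9$. For orthogonal bases this is the theorem of Lev and Matolcsi. We also prove that a convex body having such a basis with any given condition number $K$ is a polytope whose number of facets is bounded in terms of $d$ and $K$ only.
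\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Let $\Om\subset\R^d$ be a bounded measurable set, and write $e_\lam(x)=e^{2\pi i\dotprod{\lam}{x}}$. The system $E(\Lam)=\{e_\lam\}_{\lam\in\Lam}$, where $\Lam\subset\R^d$, is a \emph{Riesz basis} in $L^2(\Om)$ with bounds $A,B>0$ if it is complete and
\begin{equation}\label{eq:riesz}
A\sum|c_\lam|^2\le\Big\|\sum c_\lam e_\lam\Big\|^2_{L^2(\Om)}\le B\sum|c_\lam|^2
\end{equation}
for all $\{c_\lam\}\in\ell^2(\Lam)$. We call $K=B/A$ the \emph{condition number}. What does a basis with a given condition number tell us about the shape of $\Om$?

The case $K=1$ is that of orthogonal bases, and the question is then Fuglede's \cite{Fug74}. Lev and Matolcsi \cite{LM22} proved that a convex body has an orthogonal basis of exponentials if and only if it tiles the space by translations. The planar case, and the case of three-dimensional polytopes, were settled earlier in \cite{IKT03} and \cite{GL17}.

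If $K$ is unrestricted then many more bodies are allowed. Following work on lattice polytopes \cite{LR00}, \cite{GL14}, Debernardi and Lev \cite{DL22} constructed a Riesz basis of exponentials for every zonotope. In the negative direction, Kozma, Nitzan and Olevskii \cite{KNO23} showed that a basis on the disk cannot be nearly orthogonal. Recently Ortega-Cerd\`a \cite{OC26} and Wan \cite{Wan26} proved that the disk and the triangle have no Riesz basis of exponentials at all. The result in \cite{OC26} covers all convex bodies with $C^2$ boundary in dimensions $d\ge2$.

To our knowledge, little is known between these two extremes. For example, an octagon with two very short opposite sides is close to a hexagon which tiles. One could expect its best condition number to approach $1$ as these sides shrink. Likewise, one could expect that adding tiny facets to a polytope has little effect on the condition number.

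\subsection{}
We show that neither of these is the case. Our first result says that Fuglede's conjecture for convex bodies needs much less than orthogonality.

\begin{thm}\label{thmA}
Let $\Om\subset\R^d$ be a convex body. If $L^2(\Om)$ has a Riesz basis of exponentials with condition number $K<16/9$, then $\Om$ tiles the space by translations along a lattice. In particular, $L^2(\Om)$ has an orthogonal basis of exponentials.
\end{thm}

Thus the infimum of the condition numbers for a convex body is either $1$ or at least $16/9$, in every dimension.

By a theorem of Minkowski, a convex tile is a polytope with a bounded number of facets. Our second result extends this to every value of $K$.

\begin{thm}\label{thmB}
There is a function $N(d,K)$ with the following property. If a convex body $\Om\subset\R^d$ has a Riesz basis of exponentials with condition number $K$, then $\Om$ is a polytope with at most $N(d,K)$ facets. In the plane one can take $N(2,K)=(2K)^{C\sqrt K}$, where $C$ is an absolute constant.
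\end{thm}

So each bound on the condition number is met by only finitely many combinatorial types of polytopes. In the plane, every Riesz basis of exponentials on a convex $n$-gon, whatever its shape, satisfies
\[
K\ge c\,(\log n/\log\log n)^2 .
\]
The bases constructed in \cite{DL22} must therefore degenerate as the number of facets grows, and so must any others. The same method gives a quantitative form of the theorem on the ball, for sets that need not be convex.

\begin{thm}\label{thmC}
Let $\mathbb B$ be the open unit ball in $\R^d$, $d\ge2$, and let $\Om$ be a measurable set with $(1-\delta)\mathbb B\subset\Om\subset\mathbb B$, where $0<\delta<1/100$. Then every Riesz basis of exponentials in $L^2(\Om)$ satisfies
\[
K\ge c_d\Big(\frac{\log(1/\delta)}{\log\log(1/\delta)}\Big)^2 .
\]
\end{thm}

We do not know whether the constant $16/9$ or these growth rates are sharp. Nor do we determine which polytopes have a Riesz basis of exponentials.

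\subsection{}
A Riesz basis for $\Om$ is a Riesz basis for each translate of $\Om$. Take a function $f$ supported near the origin, and expand it on a translate that barely contains the origin. Now move the translate slightly, so that the origin leaves it. The sum of the series must have substantial mass on the thin crescent that has entered. Testing on functions with small support goes back to \cite{KNO23}, and crossing the boundary is the mechanism in \cite{OC26}.

If $\Om$ has many facets, then this can be done in many ways, with almost disjoint crescents. The new point is that many of the resulting expansions are nearly the same. Each one is approximated by $O(\sqrt K)$ steps of Chebyshev iteration, and at each step a pigeonhole argument keeps a large family of translates together. But one function cannot have substantial mass on many disjoint sets. This gives Theorems \ref{thmB} and \ref{thmC}, see Sections \ref{sect:rank} and \ref{sect:facets}.

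For Theorem \ref{thmA} we verify the Venkov--McMullen conditions. The central symmetry of $\Om$ and of its facets is proved in Section \ref{sect:symmetry}, by a dimension count in the spirit of Landau \cite{Lan67}. The condition on belts is proved in Section \ref{sect:belts}, by an approximate version of the weak tiling argument of \cite{LM22}.

\section{Preliminaries}

Throughout the paper $d\ge2$, the set $\Om$ is bounded, measurable and contains a ball, and $E(\Lam)$ is a Riesz basis in $L^2(\Om)$ with bounds $A,B$. Convex bodies are taken to be open. We regard $L^2(U)$ as a subspace of $L^2(\R^d)$, and $\one_U$ as a multiplication operator.

\subsection{The frame operator}
The bounds \eqref{eq:riesz} hold on every translate $U$ of $\Om$. By duality, $A\|g\|^2\le\sum|\hat g(\lam)|^2\le B\|g\|^2$ for $g\in L^2(U)$, see \cite{You01}. For compactly supported $g\in L^2(\R^d)$ define
\[
Tg=\sum_{\lam\in\Lam}\hat g(\lam)e_\lam .
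\]
The series converges in $L^2_{\mathrm{loc}}$. We put
\begin{equation}\label{eq:kappa}
\kappa=(\sqrt B-\sqrt A)^2,\qquad a=A-\kappa=2\sqrt{AB}-B .
\end{equation}
Notice that $a>0$ if $K<4$, and that $2a>B$ if $K<16/9$.

\begin{lem}\label{lem:T}
Let $U,V$ be translates of $\Om$, let $g\in L^2(U)$, and put $\rho=\dotprod{Tg}{g}$.
\begin{enumerate}
\item[(i)] We have $A\|g\|^2\le\rho\le B\|g\|^2$ and $A\rho\le\|\one_VTg\|^2\le B\rho$.
\item[(ii)] If $g$ vanishes outside $O\subset U$, then $\|\one_{U\setminus O}Tg\|^2\le\kappa\rho$.
\item[(iii)] If $W$ is a union of $M$ translates of $\Om$, then $0\le\one_WT\one_W\le MB$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $\rho=\sum|\hat g(\lam)|^2$, part (i) restates the bounds above. Part (iii) follows by splitting a function into $M$ pieces with disjoint supports. For (ii) let $\|g\|=1$ and $G=\one_UT\one_U$. On $L^2(U)$ we have $(B-G)(G-A)\ge0$, so $\|Gg\|^2\le(A+B)\rho-AB$. Also $\|\one_OGg\|\ge\rho$. Hence
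\[
\|\one_{U\setminus O}Tg\|^2\le(A+B)\rho-AB-\rho^2\le\kappa\rho. \qedhere
\]
\end{proof}

\subsection{Convex polytopes}
We will use three classical results.

\begin{prop}[Klee \cite{Kle59}]\label{prop:klee}
If all the two-dimensional sections of a convex body through an interior point are polygons, then the body is a polytope.
\end{prop}

\begin{prop}[Minkowski, see \cite{Sch14}]\label{prop:mink}
If each facet of a convex polytope has a parallel facet of the same area, then the polytope is centrally symmetric.
\end{prop}

A \emph{ridge} is a face of dimension $d-2$. In a centrally symmetric polytope with centrally symmetric facets, each ridge generates a \emph{belt}. This is a cycle of an even number of facets, at least four, all parallel to the ridge.

\begin{prop}[Venkov \cite{Ven54}, McMullen \cite{McM80}]\label{prop:VM}
Suppose that a convex polytope is centrally symmetric, that its facets are centrally symmetric, and that each belt consists of four or six facets. Then the polytope tiles the space by translations along a lattice.
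\end{prop}

\section{Families of translates}\label{sect:rank}

\subsection{}
Fix $M\ge2$. We call two sets $P,P^*\subset\R^d$ \emph{admissible} if the following hold.
\begin{enumerate}
\item[(a)] Some ball $O$ is contained in $\Om-q$ for all $q\in P$, and is disjoint from $\Om-p$ for all $p\in P^*$.
\item[(b)] All these translates lie in a set $W$ which is a union of $M$ translates of $\Om$.
\end{enumerate}

\begin{definition}\label{def:rank}
Let $P,P^*$ be admissible and let $\eps>0$. A set $Q\subset P$ \emph{has rank $0$} if there are $n\ge1/\eps$ pairs $(q_i,p_i)\in Q\times P^*$ such that no point lies in more than $M$ of the sets $(\Om-p_i)\setminus(\Om-q_i)$.

The set $Q$ \emph{has rank $r+1$} if, for every absolutely continuous probability measure $\nu$ on $\R^d$, it has a subset $Q'$ of rank $r$ such that
\[
\nu\big((\Om-q)\,\triangle\,(\Om-q')\big)\le\eps,\qquad q,q'\in Q'.
\]
\end{definition}

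A set that contains a set of rank $r$ also has rank $r$. In particular, rank $r+1$ implies rank $r$.

\begin{lem}\label{lem:rank}
There is an absolute constant $C_0$ such that, for $\eps=(2MK)^{-C_0}$, the set $P$ does not have rank $\lceil6\sqrt K\rceil$.
\end{lem}

\subsection{}
\emph{Proof of Lemma \ref{lem:rank}.}
Suppose that it does. Fix a unit vector $f\in L^2(O)$. For $q\in P$ write $U_q=\Om-q$, and let $G_q=\one_{U_q}T\one_{U_q}$. The spectrum of $G_q$ on $L^2(U_q)$ lies in $[A,B]$.

\emph{Step 1.} We solve the equation $G_qg=f$ approximately. Choose an odd integer $k$ with $4\sqrt K\le k\le6\sqrt K$, and define a polynomial $r$ of degree $(k-1)/2$ by
\[
r(B\sin^2\theta)=\frac{\sin k\theta}{k\sin\theta}.
\]
Then $r(0)=1$, $|r|\le1$ on $[0,B]$, and $r(t)^2\le A/(16t)\le1/16$ on $[A,B]$. Put $\psi(t)=(1-r(t))/t$ and $g_q=\psi(G_q)f$, so that
\[
\one_{U_q}Tg_q=f-r(G_q)f .
\]
Let $\sigma=\dotprod{G_q^{-1}f}{f}\ge1/B$. By the spectral theorem,
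\[
\dotprod{Tg_q}{g_q}\ge\tfrac9{16}\sigma,\qquad \|r(G_q)f\|^2\le\tfrac1{16}A\sigma .
\]
If $V=\Om-p$ with $p\in P^*$, then $f$ vanishes on $V$. Lemma \ref{lem:T}(i) therefore gives
\begin{equation}\label{eq:crescent}
\|\one_{V\setminus U_q}Tg_q\|^2\ge\tfrac9{16}A\sigma-\tfrac1{16}A\sigma\ge\frac1{2K}.
\end{equation}

\emph{Step 2.} We find one function which is close to many of the $g_q$. Let $L=\one_W(2T/B-I)\one_W$ and $S_q=\one_{U_q}L\one_{U_q}$. Then $\|L\|\le2M$, and each $S_q$ is a self-adjoint contraction. Expand $\psi$ in Chebyshev polynomials,
\[
\psi(t)=\sum_{l\le(k-3)/2}c_l\,\mathsf T_l(2t/B-1),\qquad\text{so that}\qquad g_q=\sum_lc_l\,\mathsf T_l(S_q)f .
\]
By Markov's inequality, $|\psi|\le\sup|r'|\le k^2/(2B)$ on $[0,B]$. Hence $\sum|c_l|\le k^3/B$.

Suppose that $Q$ has rank $s+2$ and that $\|y\|\le2$. Apply Definition \ref{def:rank} to the normalized measure $|y|^2dx$, and fix a point $q_0$ in the subset obtained. Apply the definition again, to the normalized measure $|L\one_{U_{q_0}}y|^2dx$. We get a set $Q'\subset Q$ of rank $s$. For $q,q'\in Q'$,
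\begin{align*}
S_qy-S_{q'}y={}&\one_{U_q}L(\one_{U_q}-\one_{U_{q_0}})y+(\one_{U_q}-\one_{U_{q'}})L\one_{U_{q_0}}y\\
&+\one_{U_{q'}}L(\one_{U_{q_0}}-\one_{U_{q'}})y ,
\end{align*}
and so $\|S_qy-S_{q'}y\|\le12M\sqrt\eps$.

Now put $y_0=f$, and start with the set $P$. Given $y_l$, shrink the current set in this way with $y=y_l$. Pick any $q'$ in the new set, and define $y_{l+1}=2S_{q'}y_l-y_{l-1}$, or $y_1=S_{q'}y_0$ if $l=0$. For every $q$ that survives, the $y_l$ satisfy the recurrence for $\mathsf T_l(S_q)f$ with errors of norm at most $\eta=24M\sqrt\eps$.

An error made at step $j$ is multiplied at step $l$ by $\mathsf U_{l-j}(S_q)$, where $\mathsf U_m$ is the Chebyshev polynomial of the second kind. This operator has norm at most $l-j+1$. Hence
\[
\|y_l-\mathsf T_l(S_q)f\|\le l^2\eta .
\]
If $C_0$ is large then $k^2\eta\le1$, so $\|y_l\|\le2$ and the construction can continue. It uses fewer than $k$ ranks in total, and we end with a set $Q$ of rank $0$. The function $g=\sum c_ly_l$ satisfies, for $C_0$ large,
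\begin{equation}\label{eq:close}
\|\one_WTg\|\le2Mk^3,\qquad \|\one_WT(g-g_q)\|\le Mk^5\eta\le\frac1{4\sqrt K}\quad(q\in Q).
\end{equation}

\emph{Step 3.} Take the $n\ge1/\eps$ pairs $(q_i,p_i)$ given by Definition \ref{def:rank}. By \eqref{eq:crescent} and \eqref{eq:close}, the integral of $|Tg|^2$ over each set $(\Om-p_i)\setminus(\Om-q_i)$ is at least $1/(16K)$. Summing over $i$ gives $n/(16K)\le M(2Mk^3)^2$. This contradicts $n\ge1/\eps$ when $C_0$ is large.
\qed

\section{The number of facets}\label{sect:facets}

\subsection{}
The simplest families of high rank are the ordered ones.

\begin{lem}\label{lem:ordered}
Let $P=\{q_1,\dots,q_n\}$ and $P^*=\{p_1,\dots,p_n\}$ be admissible. Suppose that for every $x\in\R^d$:
\begin{enumerate}
\item[(i)] $x$ lies in at most $M$ of the sets $(\Om-p_i)\setminus(\Om-q_i)$;
\item[(ii)] the sequence $\one_\Om(x+q_i)$, $1\le i\le n$, changes its value at most $M$ times.
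\end{enumerate}
Then $n\le(2MK)^{C\sqrt K}$, where $C$ is an absolute constant.
\end{lem}

\begin{proof}
Take any subsequence of the $q_i$ and any probability measure $\nu$. By (ii), the $\nu$-measures of the symmetric differences of consecutive translates add up to at most $M$. So the subsequence splits into at most $2M/\eps$ blocks, in each of which all the symmetric differences have measure at most $\eps$. By (i) and induction, any subsequence with at least $(2M/\eps)^r/\eps$ terms has rank $r$. It remains to apply Lemma \ref{lem:rank}.
\end{proof}

\subsection{}
\emph{Proof of Theorem \ref{thmC}.}
Constants in this proof depend only on $d$. Let $\omega(t)$, $0\le t\le1$, be the image of the curve $(t,t^2,\dots,t^{d-1})$ on the unit sphere under inverse stereographic projection. It is a rational curve of degree $m=2d-2$ which lies in no affine hyperplane. Put $\omega_i=\omega(i/n)$, $1\le i\le n$.

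For a unit vector $e$ and $\alpha\in\R$, the numerator of $\dotprod{e}{\omega(t)}-\alpha$ is a polynomial of degree at most $m$ whose norm is bounded below. By Lagrange interpolation, a slab of width $cn^{-m}$ contains at most $m$ of the points $\omega_i$.

Let $\eta=\sqrt\delta$ and $n=\lfloor c'\eta^{-1/m}\rfloor$, where $c'$ is small. We may assume that $n\ge1$. Put $q_i=(1-\eta)\omega_i$ and $p_i=(1+\eta)\omega_i$. These form admissible sets, with $O=\frac\eta2\mathbb B$ and with $M$ depending only on $d$. We check the conditions of Lemma \ref{lem:ordered}.

Let $x\in(\Om-p_i)\setminus(\Om-q_i)$. Then $|x+p_i|<1$ and $|x+q_i|\ge1-\delta$. Subtracting the squares gives $4\eta(1+\dotprod{x}{\omega_i})\le2\eta^2$, so $|x|\ge3/4$. Since $|x+q_i|^2=1+O(\eta)$, the point $\omega_i$ lies in a slab of width $O(\eta)$ determined by $x$. This proves (i).

In (ii) we may assume that $|x|\ge\eta/2$, since otherwise the sequence is constant. The condition $1-\delta\le|x+q_i|<1$ then confines $\omega_i$ to a slab of width $4\eta$, so it holds for at most $m$ indices. For the other indices, $\one_\Om(x+q_i)$ is determined by the sign of $|x+q_i|^2-1$. This is the sign of a polynomial in $i/n$ of degree at most $m$, and (ii) follows.

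Lemma \ref{lem:ordered} now gives $\log(1/\delta)\le C\sqrt K\log(2K)$, which implies the theorem.
\qed

\subsection{}
In the rest of this section $\Om$ is a convex body. Fix a two-dimensional plane that meets $\Om$, and choose horizontal and vertical directions in it. Let $e$ be the upward unit vector. Apart from at most four points, the extreme points of the closed section lie on its upper or lower boundary, strictly between its two vertical supporting lines. By symmetry it is enough to count those on the upper boundary.

Let $z_1,\dots,z_n$ be such extreme points, ordered from left to right, and put
\[
q_i=z_i-\delta e,\qquad p_i=z_i+\delta e .
\]
We take $\delta>0$ so small that $q_i\in\Om$ for all $i$, and
\begin{equation}\label{eq:above}
q_j\text{ lies above the segment }[p_i,p_l]\text{ whenever }i<j<l .
\end{equation}
The sets $P=\conv\{q_i\}$ and $P^*=\{p_i\}$ are admissible. Indeed, $P$ is a compact subset of $\Om$, and $p_i\notin\overline\Om$. For small $\delta$ all the translates lie in $2(\Om-\Om)$. By John's theorem this set is covered by $M=M(d)$ translates of $\Om$.

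A sequence of points $w_1,\dots,w_m$ will be called a \emph{chain} if there are disjoint intervals of indices $I_1<\dots<I_m$, and indices $c_j\in I_j$, such that $w_j$ belongs to $\conv\{q_i:i\in I_j\}$ and lies on the vertical line through $q_{c_j}$. The sequence $q_1,\dots,q_n$ is a chain.

Let $i<j<l$. Consider the line through the last point indexed by $I_i$ and the first point indexed by $I_l$. The point $w_j$ lies strictly above this line, while $w_i$ and $w_l$ do not. So the points of a chain lie on the graph of a concave function.

Also, $w_j$ lies below $p_{c_j}$, and by \eqref{eq:above} it lies above $[p_{c_i},p_{c_l}]$. Thus $w_j\in\conv\{p_{c_i},p_{c_j},p_{c_l}\}$. If a convex set contains these three points then it contains $w_j$. It follows that
\begin{equation}\label{eq:overlap}
\text{no point lies in three of the sets }(\Om-p_{c_j})\setminus(\Om-w_j).
\end{equation}

\subsection{}
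\emph{Proof of Theorem \ref{thmB} for $d=2$.}
Write $\Om=\{(s,h):\varphi_-(s)<h<\varphi_+(s)\}$, where $s$ ranges over an open interval, $\varphi_+$ is concave and $\varphi_-$ is convex. Given $y=(y_1,y_2)$, the point $(s,\varphi_+(s))+y$ belongs to $\Om$ exactly when
\[
\varphi_+(s)+y_2-\varphi_-(s+y_1)>0\quad\text{and}\quad\varphi_+(s+y_1)-\varphi_+(s)>y_2 .
\]
The first expression is concave in $s$, and the second is monotone. So these $s$ form an interval. Hence the sequence $\one_\Om(x+q_i)$ changes its value at most twice. By \eqref{eq:overlap} and Lemma \ref{lem:ordered} we get $n\le(2K)^{C\sqrt K}$, as required.
\qed

\subsection{}
When $d\ge3$, the sequence $\one_\Om(x+q_i)$ may change its value many times. We overcome this by moving the points into the interior of $P$.

\begin{lem}\label{lem:chain}
Let $L=\lceil16/\eps\rceil$, and let $\nu$ be a probability measure on $\R^d$. The convex hull of any chain of length $(3m+2)^L$ contains a chain of length $m$, whose convex hull $Q'$ satisfies
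\[
\nu\big((\Om-q)\,\triangle\,(\Om-q')\big)\le\eps,\qquad q,q'\in Q'.
\]
\end{lem}

\begin{proof}
Let $\{w_j\}$ be the given chain. For an interval of indices $J$ put
\[
\Delta(J)=\conv\{w_j:j\in J\},\qquad X(J)=\Om-\Delta(J).
\]
Thus $x\in X(J)$ if and only if the convex set $\Om-x$ meets $\Delta(J)$.

Start with the whole index set, and split it into $b=3m+2$ equal intervals. If $\nu(X(\cdot))$ is smaller by more than $\eps/16$ for one of them, pass to that interval and repeat. This can happen at most $L-1$ times. So we reach an interval $J$, with parts $J_1<\dots<J_b$, such that
\begin{equation}\label{eq:plateau}
\nu\big(X(J)\setminus X(J_i)\big)\le\eps/16,\qquad1\le i\le b .
\end{equation}

For $i=3,6,\dots,3m$, let $\ell_i$ be the line through the first point indexed by $J_{i-1}$ and the last point indexed by $J_{i+1}$. Let $w'_i$ be the point of $\ell_i$ vertically below some point indexed by $J_i$. The points $w'_i$ form a chain of length $m$, contained in $\Delta(J)$.

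The sets $\Delta(J_{i-1})$ and $\Delta(J_{i+1})$ lie on or above $\ell_i$, one to the left and one to the right of $w_i'$. The sets $\Delta(J_1)$ and $\Delta(J_b)$ lie on or below $\ell_i$, also on opposite sides of $w_i'$. So any convex set that meets all four of them contains $w'_i$. That is,
\[
X(J_1)\cap X(J_{i-1})\cap X(J_{i+1})\cap X(J_b)\subset\Om-w'_i .
\]

Each $q\in Q'$ is a convex combination of three of the points $w'_i$. Hence $\Om-q$ contains an intersection of at most eight of the sets $X(J_i)$. It is also contained in $X(J)$. By \eqref{eq:plateau}, $\nu(X(J)\setminus(\Om-q))\le\eps/2$, and the lemma follows.
\end{proof}

\subsection{}
\emph{Proof of Theorem \ref{thmB} for $d\ge3$.}
Take $\eps$ as in Lemma \ref{lem:rank}, and define $n_0=\lceil1/\eps\rceil$ and $n_{r+1}=(3n_r+2)^L$. By \eqref{eq:overlap} and Lemma \ref{lem:chain}, the convex hull of a chain of length $n_r$ has rank $r$. Hence $n<n_{\lceil6\sqrt K\rceil}$.

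We conclude that every planar section of $\overline\Om$ through an interior point is a polygon with at most $n^*=n^*(d,K)$ vertices. By Proposition \ref{prop:klee}, $\Om$ is a polytope. The other planar sections are limits of these, so they also have at most $n^*$ vertices.

It remains to bound the number of facets of a $k$-dimensional polytope all of whose planar sections have at most $n^*$ vertices. We show by induction that it is at most $N_k$, where $N_2=n^*$ and $N_k=(N_{k-1}+1)^{n^*}$. (For $k=3$ sharp estimates are given in \cite{CEG89}.)

Call two facets adjacent if they share a face of dimension $k-2$. By the inductive hypothesis, each facet is adjacent to at most $N_{k-1}$ others. Given two facets, take a generic plane that meets the relative interiors of both. It misses all faces of dimension at most $k-3$. So the boundary of the section joins the two facets by a path of at most $n^*$ steps in the adjacency graph. A graph with degrees at most $N_{k-1}$ and diameter at most $n^*$ has at most $N_k$ vertices.
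\qed

\section{Central symmetry}\label{sect:symmetry}

In this section we prove the following statement.

\begin{prop}\label{prop:sym}
If $\Om$ is a convex polytope and $K<4$, then $\Om$ and all its facets are centrally symmetric.
\end{prop}

For orthogonal bases this is due to Kolountzakis \cite{Kol00} and to Greenfeld and Lev \cite{GL17}.

\subsection{}
Fix a large cube $\mathcal Q$ that contains a neighborhood of $\overline\Om$. Let $\chi$ be a real, even, smooth function of compact support, equal to $1$ near $\mathcal Q-\mathcal Q$. The set $\Lam$ is uniformly discrete, so $\sum_\lam\hat\chi(\xi-\lam)$ is a bounded real function. The Fourier multiplier with this symbol has the same compression to $L^2(\mathcal Q)$ as $T$. In this section we let $T$ denote this multiplier. It is bounded and self-adjoint, and it commutes with translations.

By a \emph{word} we mean a finite product whose factors are $T$ or indicator functions of bounded measurable sets. Let $\mathfrak A$ be the $C^*$-algebra on $L^2(\mathcal Q)$ generated by the compressions of the words. Let $\Pi_R$ be the Fourier projection onto the ball $R\mathbb B$, whose volume is $v_R$. For $Z\in\mathfrak A$ put
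\[
\tau(Z)=\lim_{R\to\infty}v_R^{-1}\operatorname{Tr}(\Pi_RZ\Pi_R),\qquad\|Z\|_2^2=\tau(Z^*Z),
\]
where the limit is taken along a fixed ultrafilter. Then $\tau$ is a positive functional, and $\tau(\one_D)=|D|$.

We claim that $\tau$ is a trace. By dominated convergence,
\[
\|[\one_D,\Pi_R]\|_{\HS}^2=\int|\hat\one_D(\xi)|^2\,\big|R\mathbb B\,\triangle\,(R\mathbb B+\xi)\big|\,d\xi=o(v_R),
\]
while $T$ commutes with $\Pi_R$. So $\|[Y,\Pi_R]\|_{\HS}^2=o(v_R)$ for every word $Y$. Since $\|Z\Pi_R\|^2_{\HS}=O(v_R)$ for $Z\in\mathfrak A$, it follows that $\tau(YZ)=\tau(ZY)$ on $\mathfrak A$. In particular $\|Z^*\|_2=\|Z\|_2$.

\subsection{}
The sets below depend on a parameter that tends to zero. We call such a set \emph{tame} if it lies in $\mathcal Q$ and is a Boolean combination of a bounded number of halfspaces, with normals from a fixed finite set. Two tame sets $S,S'$ are \emph{transversal} if
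\[
\sup_{y\in\R^d}|S\cap(S'+y)|=o(|S|).
\]

\begin{lem}\label{lem:trans}
Let $S,S'$ be transversal, and let $\Phi$ be a word of fixed length in $T$ and indicator functions of tame sets. Then $\|\one_{S'}\Phi\one_S\|_2^2=o(|S|)$.
\end{lem}

\begin{proof}
Fix $\eps>0$. Let $F$ be an operator on $L^2(\R^d)$ with $\|F\|_{\HS}=1$. Let $\Phi'$ run over all the words obtained from $\Phi$ by moving the halfspaces parallel to themselves. We claim that the operators $\Phi'F$ have an $\eps$-net in the Hilbert--Schmidt norm whose size is bounded by a constant $C_\eps$, independent of $F$.

Indeed, $D\mapsto\|\one_DF\|^2_{\HS}$ is an absolutely continuous probability measure. In each normal direction, cut the space into boundedly many slabs of small measure, and round each halfspace to the nearest cut. This gives a net for the products $\one_DF$. Induction on the length of the word proves the claim.

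Now take a fine grid, and let $I+x_j$ be its cubes contained in $S$. Let $S_0$ be their union, and put $F_R=\one_I\Pi_R/\|\one_I\Pi_R\|_{\HS}$. By the trace property and translation invariance,
\[
\|\one_{S'}\Phi\one_{S_0}\|_2^2=\lim_R\sum_j|I|\,\|\one_{S'-x_j}\Phi_jF_R\|^2_{\HS},
\]
where $\Phi_j$ is the word $\Phi$ with all its sets translated by $-x_j$. Replace each $\Phi_jF_R$ by a nearest element $F'$ of the net, and then sum over all the elements of the net. For each $F'$ we have
\[
\sum_j|I|\,\|\one_{S'-x_j}F'\|_{\HS}^2\le\|F'\|_{\HS}^2\,\sup_y|I|\,\#\{j:x_j\in S'+y\}.
\]
Letting the mesh of the grid tend to zero, we obtain
\[
\|\one_{S'}\Phi\one_S\|_2^2\le2\eps^2|S|+C'_\eps\sup_y|S\cap(S'+y)| .
\]
Since $\eps$ is arbitrary, the lemma follows.
\end{proof}

\subsection{}
Put $c=\sqrt{aA}$, which is positive since $K<4$. We call a pair of sets $(D,D')$ \emph{invertible} if the operator $\one_{D'}T\one_D:L^2(D)\to L^2(D')$ and its adjoint are both bounded below by $c$. The pair of empty sets is invertible.

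If $U,V\subset\mathcal Q$ are translates of $\Om$, then the pair $(U\setminus V,V\setminus U)$ is invertible. Indeed, for $g\in L^2(U\setminus V)$, Lemma \ref{lem:T} gives
\[
\|\one_{V\setminus U}Tg\|^2=\|\one_VTg\|^2-\|\one_{U\cap V}Tg\|^2\ge(A-\kappa)\rho\ge c^2\|g\|^2,
\]
and the same holds with $U$ and $V$ interchanged.

\begin{lem}\label{lem:patch}
Let $(D_0,D_0')$ and $(D_1,D_1')$ be invertible pairs of tame sets, and let $S$ be tame. Put
\[
D=(D_0\setminus S)\cup(D_1\cap S),\qquad D'=(D_0'\setminus S)\cup(D_1'\cap S),
\]
and $S'=\big((D_0\triangle D_1)\cup(D_0'\triangle D_1')\big)\setminus S$. If $S,S'$ are transversal, then $|D|-|D'|=o(|S|)$.
\end{lem}

\begin{proof}
Let $Z=\one_{D'}T\one_D$ and $Z_1=\one_{D_1'}T\one_{D_1}$. Fix a continuous real function $\phi$ on $[0,\infty)$ with $\phi(0)=1$, which vanishes on $[c^2/4,\infty)$. Put $Y=\phi(Z^*Z)\one_D$ and $Y'=\phi(ZZ^*)\one_{D'}$. The function $1-\phi^2$ vanishes at $0$, so it has the same trace at $Z^*Z$ and at $ZZ^*$. Thus
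\[
|D|-\|Y\|_2^2=|D'|-\|Y'\|_2^2 .
\]
By symmetry, it is enough to show that $\|Y\|_2^2=o(|S|)$.

Let $g$ be in the range of $Y$. Then $g\in L^2(D)$ and $\|Zg\|\le\frac c2\|g\|$. Since $D\setminus S\subset D_0$ and $D_0'\subset D'\cup S$, we have
\[
c\,\|\one_{D\setminus S}\,g\|\le\|\one_{D_0'}T\one_{D\setminus S}\,g\|\le\|Zg\|+\|\one_STg\|+\|T\|\,\|\one_Sg\| .
\]
Hence $\|g\|^2\le C(\|\one_Sg\|^2+\|\one_STg\|^2)$. This implies that
\begin{equation}\label{eq:Y}
\|Y\|_2^2\le C\big(\|Y\one_S\|_2^2+\|YT\one_S\|_2^2\big).
\end{equation}

Let $\psi$ be a polynomial within $\eps$ of $\phi$ on $[0,\|T\|^2]$. The pair $(D_1,D_1')$ is invertible, so $\phi(Z_1^*Z_1)\one_{D_1}=0$. Therefore $Y$ is within $2\eps$, in operator norm, of
\[
\psi(Z^*Z)\one_D-\psi(Z_1^*Z_1)\one_{D_1}.
\]
By telescoping, this difference is a fixed linear combination of products, each containing a factor $\one_D-\one_{D_1}$ or $\one_{D'}-\one_{D_1'}$. These factors are supported in $S'$. By Lemma \ref{lem:trans}, the right-hand side of \eqref{eq:Y} is at most $C'\eps^2|S|+o(|S|)$. Since $\eps$ is arbitrary, this completes the proof.
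\end{proof}

\subsection{}
\emph{Proof of Proposition \ref{prop:sym}.}
Let $F$ be a facet of $\Om$, with outer unit normal $u$ and hyperplane $H$. Let $H'$ be the opposite supporting hyperplane, and put $F'=\overline\Om\cap H'$. For small $h>0$ consider the invertible pair
\[
\Gamma=(\Om+hu)\setminus\Om,\qquad\Gamma'=\Om\setminus(\Om+hu).
\]
Let $\Sigma$ be the $h$-neighborhood of the hyperplanes of the facets not parallel to $H$. Outside $\Sigma$, and up to null sets, $\Gamma$ and $\Gamma'$ coincide with the prisms $F+[0,h]u$ and $F'+[0,h]u$ respectively. Inside $\mathcal Q$, any translate of $\Sigma$ meets the $h$-neighborhood of $H\cup H'$ in a set of measure $O(h^2)$.

First apply Lemma \ref{lem:patch} with $D_0=D_0'=\emptyset$ and $(D_1,D_1')=(\Gamma,\Gamma')$, where $S$ is the $h$-neighborhood of $H\cup H'$ in $\mathcal Q$. Then $S'\subset\Sigma$ up to a null set, so $S,S'$ are transversal. Denoting $(d-1)$-dimensional measure by $m_{d-1}$, we have
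\[
|D|-|D'|=h\big(m_{d-1}(F)-m_{d-1}(F')\big)+O(h^2),
\]
and the lemma says that this is $o(h)$. So $F'$ is a facet of the same area as $F$. By Proposition \ref{prop:mink}, $\Om$ is centrally symmetric. In particular, $F'$ is a translate of $-F$.

For $d=2$ we are done, so let $d\ge3$. Let $w\perp u$ be a unit normal to a ridge contained in $F$. Let $R^+$ and $R^-$ be the faces of $F$ on which $\dotprod{x}{w}$ attains its maximum $\alpha^+$ and its minimum $\alpha^-$. Let $r^\pm$ be their $(d-2)$-dimensional measures. The corresponding numbers for $F'$ are $r^\mp$.

Let $s\to0$ and $h=s^2$. We apply Lemma \ref{lem:patch} with
\[
(D_0,D_0')=(\Gamma,\Gamma'),\qquad(D_1,D_1')=(\Gamma+sw,\Gamma'+sw).
\]
The set $S$ consists of the two rods
\[
\{x\in\mathcal Q:\operatorname{dist}(x,H)\le h,\ |\dotprod{x}{w}-\alpha^\pm|\le2s\},
\]
together with the two rods defined in the same way for $F'$ and $H'$. Then $|S|$ is comparable to $hs$.

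Outside $\Sigma\cup(\Sigma+sw)$, almost every point of $S'$ is within $h$ of $H\cup H'$, and within $2s$ of a ridge of $F$ or $F'$ that is not parallel to $R^\pm$. Hence
\[
\sup_y|S\cap(S'+y)|=O(h^2+hs^2)=o(hs),
\]
and $S,S'$ are transversal.

Translating $F$ by $sw$ increases its area in the strip $|\dotprod{x}{w}-\alpha^+|\le2s$ by $sr^++o(s)$. It decreases its area in the strip $|\dotprod{x}{w}-\alpha^-|\le2s$ by $sr^-+o(s)$. The same computation applies to $F'$. Therefore
\[
|D|-|\Gamma|=hs(r^+-r^-)+o(hs),\qquad|D'|-|\Gamma'|=hs(r^--r^+)+o(hs).
\]
Since $|\Gamma|=|\Gamma'|$, the lemma gives $r^+=r^-$. By Proposition \ref{prop:mink}, applied in $H$, the facet $F$ is centrally symmetric.
\qed

\section{Belts and tiling}\label{sect:belts}

\subsection{}
We return to the original operator $T$. The next lemma replaces the weak tiling measure of \cite{LM22}.

\begin{lem}\label{lem:gamma}
Let $\Om$ be a convex body. There is a positive, locally finite measure $\gamma$ on $\R^d$ such that
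\begin{enumerate}
\item[(i)] $\gamma(\Om-z)\le B$ for every $z\in\R^d$;
\item[(ii)] $\gamma\big((\overline\Om-q')\setminus(\Om-q)\big)\ge a$ whenever $q\in\Om$ and $q'\notin\overline\Om$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $g_j$ be unit vectors whose supports shrink to the origin. By Lemma \ref{lem:T}(i), the measures $|Tg_j|^2dx/\dotprod{Tg_j}{g_j}$ give every translate of $\Om$ a mass between $A$ and $B$. Let $\gamma$ be a vague limit of a subsequence. Since $\Om$ is open, we get (i), and since $\overline\Om$ is compact, $\gamma(\overline\Om-q')\ge A$. Lemma \ref{lem:T}(ii) gives $\gamma((\Om-q)\setminus\{0\})\le\kappa$. As $0\notin\overline\Om-q'$, part (ii) follows.
\end{proof}

\subsection{}
\emph{Proof of Theorem \ref{thmA}.}
The case $d=1$ is trivial. For $d\ge2$, Theorem \ref{thmB} and Proposition \ref{prop:sym} show that $\Om$ is a centrally symmetric polytope with centrally symmetric facets. By Proposition \ref{prop:VM}, it remains to show that no belt has eight or more facets.

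Suppose that a ridge $R$ generates such a belt. Let $\pi$ be the orthogonal projection along $R$ onto a two-dimensional plane. The facets of the belt project onto distinct edges of $\pi(\overline\Om)$, so this is a centrally symmetric $2m$-gon with $m\ge4$. Label its vertices $v_j$ cyclically, with $v_0=\pi(R)$, and put $e_j=v_{j+1}-v_j$. Then $e_{j+m}=-e_j$.

Fix $x\in\R^d$ and a facet that is not parallel to $R$. The points $p\in R$ for which $x+p$ lies on this facet form a null set in $R$. By Fubini's theorem, we can therefore choose $p$ in the relative interior of $R$ with the following property. For $\gamma$-almost every $x$ such that $x+p\in\partial\Om$, all the facets through $x+p$ are parallel to $R$. We consider only such $x$. Near $x+p$, the set $\Om$ coincides with the cylinder $\pi^{-1}(\pi(\Om))$. Define two disjoint sets
\begin{align*}
X_+&=\{x:\ x+p\in\partial\Om,\ \pi(x+p)\in(v_m,v_{m+1}]\},\\
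X_-&=\{x:\ x+p\in\partial\Om,\ \pi(x+p)\in[v_{m-1},v_m)\}.
\end{align*}

We claim that $\gamma(X_+)\ge a$. Let $u$ be the outer normal to the edge $[v_0,v_1]$. For small $\delta>0$, Lemma \ref{lem:gamma}(ii) applies to
\[
q=p+\delta e_0-\delta^2u,\qquad q'=p+\delta e_0+\delta^2u .
\]
Let $\delta$ tend to zero along a sequence. The points $x$ for which $x+q'\in\overline\Om$ and $x+q\notin\Om$ infinitely often form a set of $\gamma$-measure at least $a$. For each of them $x+p\in\partial\Om$.

Let $\mathcal C$ be the closed tangent cone of the polygon at $\pi(x+p)$. For arbitrarily small $\delta$ we have $e_0+\delta u\in\mathcal C$ and $e_0-\delta u\notin\operatorname{int}\mathcal C$. So $e_0$ lies on a boundary ray of $\mathcal C$, and $u$ is the inner normal to that ray. In other words, $\pi(x+p)$ lies on the edge $[v_m,v_{m+1}]$, and this edge extends from it in the direction $e_0=-e_m$. This means that $x\in X_+$, and the claim is proved.

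The same argument for the edge $[v_{-1},v_0]$, with $-e_{-1}$ in place of $e_0$, gives $\gamma(X_-)\ge a$.

Since $m\ge4$, the normals to the four consecutive edges between $v_{m-2}$ and $v_{m+2}$ lie in an open half-plane. So there is a vector $y$ that points strictly inward across all four of them. Then $\gamma$-almost every $x\in X_+\cup X_-$ satisfies $x+p+\delta y\in\Om$ for all sufficiently small $\delta>0$. By Fatou's lemma and Lemma \ref{lem:gamma}(i),
\[
2a\le\gamma(X_+\cup X_-)\le B .
\]
By \eqref{eq:kappa} this means that $4\sqrt{AB}\le3B$, that is, $K\ge16/9$. This is a contradiction.

Hence $\Om$ tiles the space along a lattice. The exponentials with frequencies in the dual lattice then form an orthogonal basis in $L^2(\Om)$ \cite{Fug74}.
\qed

\end{document}
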